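\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\dt}{\partial_t}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\nm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}{Lemma}
\newtheorem{prop}{Proposition}
\newenvironment{rmk}{\paragraph{Remark}}{\par\medskip}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Incompressible Viscous Flows with Large Angular Momentum in a Ball with Complete Slip Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the three-dimensional incompressible Navier--Stokes equations in a ball with complete slip boundary. We prove that the solution is globally regular, and converges exponentially to a rigid rotation, whenever the initial angular momentum is large compared with the $H^1$ distance of the initial velocity from that rotation. This distance is arbitrary and no symmetry is assumed. Thus the Babin--Mahalov--Nicolaenko theorem on fast rotating fluids holds in the ball. The conservation of angular momentum and Korn's inequality give an estimate of higher order which is uniform in the angular velocity. The resonances between inertial waves are controlled by a $p$-adic study of the zeros of Jacobi polynomials.
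\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Description and Related Works}

Let $\Omega=B_1\subset\mathbb R^3$ be the unit ball, $\Gamma=\partial\Omega$ and $\nu>0$. We study the Navier--Stokes system
\begin{equation}\label{NS}
\dt u+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \dv u=0\quad\text{in }\Omega,\qquad u|_{t=0}=u_0,
\end{equation}
with the complete slip boundary condition
\begin{equation}\label{BC}
u\cdot\vec n=0,\qquad \vec\tau\cdot(Du)\vec n=0\quad\text{on }\Gamma .
\end{equation}
Here $Du=\frac12(\nabla u+\nabla u^\top)$, $\vec n$ is the outer normal and $\vec\tau$ is any tangent vector. Such a wall exerts no torque, so the angular momentum is conserved and every rigid rotation is a steady state. Weak solutions converge in $L^2$ to a rigid rotation; see Watanabe \cite{Wat} and Kelliher, Lacave, Lopes Filho, Nussenzveig Lopes and Titi \cite{Kel}. Those results leave open whether a large solution stays regular. We ask whether a large angular momentum forces it to.

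For periodic boxes, the regularizing effect of fast rotation is a theorem of Babin, Mahalov and Nicolaenko. They first treated non-resonant periods \cite{BMN97}, as did Gallagher \cite{Gal}, and then all periods \cite{BMN99} by counting resonant Fourier modes. The count was sharpened by Kishimoto and Yoneda \cite{KY}. In $\mathbb R^3$ the corresponding result rests on dispersion; see Chemin, Desjardins, Gallagher and Grenier \cite{CDGG}. The closest result in a bounded container is that of Mahalov and Nicolaenko \cite{MN} for cylinders. For curved walls there are boundary layer approximations, such as \cite{JDG}, but we know of no global regularity theorem for large three-dimensional data in the ball.

Two obstacles arise in the ball. First, the Coriolis operator does not commute with the Stokes operator, so the usual $H^1$ estimate degenerates as the rotation becomes fast. Second, the frequencies of inertial waves are zeros of Jacobi polynomials \cite{Bry,IJW,BR}. No lattice is available to count their resonances, and there is no parameter of the domain which could be moved to destroy them.

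Our starting point is the work of Liu \cite{Liu} on compressible flows near a slow rotation in the same domain. There the conserved angular momentum fixes the kernel of Korn's inequality, and the generators of rotations serve as global tangential derivatives. We combine these two devices with the Legendre operator of the ball, which commutes with the Coriolis operator by an observation of Colin de Verdi\`ere and Vidal \cite{CV}. This removes the first obstacle.

For the second, we prove that all but at most one of the roots of each frequency polynomial are congruent to $1$ at the prime $2$. Since $1+1+1$ is odd, every resonance involves an algebraic number of degree at most three. The product formula then confines the dangerous resonances to a thin family of waves trapped at the equator, and these can be counted. We do not need the frequencies to be distinct, or the resonances to be absent.

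Several tools are borrowed. The averaging follows Schochet \cite{Sch} and \cite{BMN97,Gal}. The cancellation in Lemma \ref{lm:green} is Greenspan's \cite{Gre}. The $2$-adic study of Legendre polynomials goes back to Wahab \cite{Wah}. Lemma \ref{lm:local} is a case of the Dwork--Robba bound \cite{DR}, the congruences in Lemma \ref{lm:finite} are of Dwork's type \cite{Dw}, and the use of the product formula is modelled on the theory of $G$-functions \cite{Bom}. We include proofs of the forms that we need.

Section \ref{sec:pre} collects the functional tools and the perturbed formulation. Section \ref{sec:energy} contains the estimates which are uniform in the angular velocity, and Section \ref{sec:res} the arithmetic of resonances. The two are combined in Section \ref{sec:syn}.

\subsection{Steady States and Main Results}

Let $H$ be the space of divergence-free fields in $L^2(\Omega)^3$ which are tangent to $\Gamma$, and let $V=H\cap H^1(\Omega)^3$. The rigid rotations form the subspace
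\[
S=\{\zeta\times x:\zeta\in\mathbb R^3\}\subset V .
\]
Each of them solves \eqref{NS}--\eqref{BC} with $p=\frac12|\zeta\times x|^2$. The $L^2$ projection of $u_0$ onto $S$ is $\zeta\times x$, where
\begin{equation}\label{zeta}
\zeta=\frac{15}{8\pi}\int_\Omega x\times u_0\,dx .
\end{equation}

\begin{thm}\label{thm:main}
For all $\nu,R>0$ there is $\omega_0=\omega_0(\nu,R)$ with the following property. Let $u_0\in V$, define $\zeta$ by \eqref{zeta}, and assume
\[
\nm{u_0-\zeta\times x}_{H^1}\le R,\qquad |\zeta|\ge\omega_0 .
\]
Then \eqref{NS}--\eqref{BC} has a global strong solution
$u\in C([0,\infty);V)\cap L^2_{\rm loc}([0,\infty);H^2)$,
and it is the only Leray--Hopf solution with this initial value. Moreover
\[
\nm{u(t)-\zeta\times x}_{H^1}\le Ce^{-\sigma t},
\]
where $\sigma>0$ depends only on $\nu$, and $C$ depends on $\nu$ and $u_0$.
\end{thm}

\begin{rmk}
The point is that $R/\nu$ is arbitrary. The threshold $\omega_0$ comes from a compactness argument and is not explicit. It depends on the perturbation only through a norm weaker than that of $H^1$; see Theorem \ref{thm:pert}.
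\end{rmk}

\section{Preliminaries}\label{sec:pre}
\subsection{Notations}

We write $\nm{\cdot}$ and $\ip\cdot\cdot$ for the norm and the inner product of $L^2(\Omega)$. The notation $A\lesssim B$ means $A\le CB$ with an absolute constant $C$. The Leray projection onto $H$ is $\PP$, and $S^\perp$ is the orthogonal complement of $S$ in $H$. We use cylindrical coordinates $(r,\theta,x_3)$ and write $x_h=(x_1,x_2)$. Set
\[
\fa(u,w)=2\int_\Omega Du:Dw\,dx,\qquad b(u,v,w)=\int_\Omega(u\cdot\nabla v)\cdot w\,dx .
\]
Spaces are complexified when necessary, and $b$ is then complex trilinear. For $u\in V$ we have $b(u,v,w)=-b(u,w,v)$.

\subsection{Korn's Inequality}

The following is contained in \cite[Lemmas 1 and 2]{Liu}; see also \cite[Lemma 4.2]{Wat}.

\begin{lm}[Korn's Inequality]\label{lm:korn}
If $u\in V\cap S^\perp$, then $\nm u_{H^1}\lesssim\nm{Du}$.
\end{lm}

The constraint $u\in S^\perp$ is propagated by the flow because
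\begin{equation}\label{cons}
\fa(u,\xi)=0,\qquad b(u,u,\xi)=-\int_\Omega u\cdot(D\xi)u\,dx=0\qquad(u\in V,\ \xi\in S).
\end{equation}
This is the conservation of angular momentum.

\subsection{Spherical Frame and the Legendre Operator}

Let $Z_i=(e_i\times x)\cdot\nabla$ and $E=x\cdot\nabla$ be the tangential and radial derivatives of \cite{Liu}. Put $\varrho=1-|x|^2$ and $M=I-x\otimes x$, so that $0\le M^2\le M$ in $\Omega$. Define
\[
|\nabla_*f|^2=|\nabla f|^2-|Ef|^2=M\nabla f\cdot\nabla\bar f=\sum_i|Z_if|^2+\varrho|\nabla f|^2 .
\]
The associated Legendre operator is
\[
\Lambda f=f-\dv(M\nabla f)=(1-\Delta+E^2+3E)f .
\]
It acts on vector fields componentwise. It is symmetric on $C^\infty(\overline\Omega)$, since $M\vec n=0$ on $\Gamma$. Let $X$ and $Y$ be the closures of the polynomials in the norms
\[
\nm f_X^2=\ip{\Lambda f}f=\nm f^2+\nm{\nabla_*f}^2,\qquad \nm f_Y^2=\nm f_X^2+\nm{\nabla f}_X^2 .
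\]
Inequalities proved for polynomials are extended by continuity without comment.

\begin{lm}\label{lm:emb} We have
\begin{gather}
\nm f_{L^4}\lesssim\nm f_X\lesssim\nm f_{H^1}\lesssim\nm{\Lambda f}\lesssim\nm f_Y,\label{chain}\\
\nm f^2\lesssim\nm{\varrho^{1/2}f}\big(\nm f+\nm{\varrho^{1/2}\nabla f}\big),\qquad \nm{\nabla f}^2\lesssim\nm f_X\nm f_Y.\label{hardy}
\end{gather}
\end{lm}

\begin{proof}
Regard $f$ as a function on $\mathbb S^4\subset\mathbb R^3\times\mathbb R^2$ which does not depend on the last two variables. The surface measure projects to $2\pi\,dx$, and the spherical gradient has length $|\nabla_*f|$. So the first inequality in \eqref{chain} is Sobolev's inequality on $\mathbb S^4$. The second is clear. For real $f$, integration by parts gives
\[
\ip{\Lambda f-f}{Ef}=\nm{Ef}^2-\tfrac12\nm{\nabla_*f}^2+\tfrac12\nm{\nabla_*f}_{L^2(\Gamma)}^2 .
\]
Hence $\nm{Ef}\lesssim\nm{\Lambda f}$, which is the third. The fourth follows from $\Lambda f=f-M:\nabla^2f+4Ef$.

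Integrating $\dv(\varrho f^2x)$ yields $2\nm f^2=\int_\Omega\varrho\,(5f^2+2fEf)\,dx$. This proves the first inequality in \eqref{hardy}. Applied to $\nabla f$, it gives the second.
\end{proof}

\subsection{Inertial Modes}

The Coriolis operator $Lu=\PP(e_3\times u)$ is bounded and skew-adjoint on $H$. Let $V_n$ consist of the fields in $H$ whose components are polynomials of degree at most $n-1$. Let $\Pi_n$ be the orthogonal projection onto $V_n$, and set $H_n=V_n\ominus V_{n-1}$ for $n\ge2$. Then $H_2=V_2=S$ and $\dim H_n\lesssim n^2$.

We use the known fact that $\PP$ maps polynomial fields to polynomial fields without raising the degree \cite{BR}, \cite[Section 2.2]{CV}. It has the following consequences.
\begin{itemize}
\item The union $V_\infty=\bigcup V_n$ is dense in $H$. It is also dense in $V$, because $\PP$ is bounded on $H^1$.
\item The operator $L$ preserves each $V_n$, hence each $H_n$.
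\item The components of a field in $H_n$ are orthogonal to all polynomials of degree less than $n-1$. As $\Lambda$ is symmetric and does not raise the degree, $\Lambda=n^2+n-1$ on $H_n$. In particular $\Lambda$ preserves $V_n$ and commutes with $L$.
\end{itemize}

Let $\mathcal R_\theta$ be the rotation about $e_3$ by the angle $\theta$. We fix an orthonormal basis $(\phi_k)$ of the complexified space $H$ such that
\[
\phi_k\in H_{n_k},\qquad L\phi_k=i\lambda_k\phi_k,\qquad \phi_k(\mathcal R_\theta x)=e^{im_k\theta}\mathcal R_\theta\phi_k(x).
\]
We call $n_k$ the degree, $m_k$ the order and $\lambda_k$ the frequency of $\phi_k$, and we put $d_k=n_k-|m_k|$. Rotation invariance and orthogonality to polynomials of lower degree give the selection rules
\begin{equation}\label{select}
b(\phi_{k_1},\phi_{k_2},\phi_{k_3})\ne0\ \Longrightarrow\ \sum_im_{k_i}=0,\quad 2\max_in_{k_i}\le\sum_in_{k_i}.
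\end{equation}

For integers $n>m\ge0$ let $Q=Q_{n,m}$ be the $m$-th derivative of the Legendre polynomial of degree $n$, normalized so that its lowest nonzero coefficient is $1$. Set
\[
f_{n,m}(x)=(1+x)Q'(x)+mQ(x).
\]
Both polynomials have degree $d=n-m$. The next lemma is Bryan's dispersion relation \cite{Bry}.

\begin{lm}\label{lm:disp}
Let $\lambda_k\neq0$. Then $|\lambda_k|<1$, $d_k\ge1$, and $\phi_k$ is the only basis element with the data $(n_k,m_k,\lambda_k)$. Moreover $\pm\lambda_k$ is a root of $f_{n_k,|m_k|}$, with the sign $+$ if $m_k\ge0$ and $-$ otherwise.
\end{lm}

\begin{proof}
We drop the index $k$. Clearly $|\lambda|\le1$. Equality would force $e_3\times\phi=\pm i\phi$, that is, $\phi=\psi\,(1,\mp i,0)$. Then $\psi$ would be harmonic on horizontal discs and zero on $\Gamma$, which is impossible.

Write $i\lambda\phi-e_3\times\phi=\nabla p$ with $\partial_\theta p=imp$. Then
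\[
\phi_h=\frac{i\lambda\nabla_hp+e_3\times\nabla_hp}{1-\lambda^2},\qquad\phi_3=\frac{\partial_3p}{i\lambda},
\]
and $p$ is a polynomial of degree exactly $n$. The condition $\phi\in H$ becomes
\[
\lambda^2\Delta_hp=(1-\lambda^2)\partial_3^2p,\qquad
Bp:=\lambda^2x_h\cdot\nabla_hp-(1-\lambda^2)x_3\partial_3p-m\lambda p=0\ \text{ on }\Gamma .
\]
The top homogeneous part $p_n$ of $p$ determines $\phi\in H_n$. It has the form $(x_1\pm ix_2)^{|m|}\sum_jc_jr^{2j}x_3^{d-2j}$, and the interior equation determines all $c_j$ from $c_0$. This gives the uniqueness. It also shows that $p_n$ is a nonzero multiple of
\[
q(x;\lambda)=\int_0^{2\pi}\big(\sqrt{1-\lambda^2}\,(x_1\cos\varphi+x_2\sin\varphi)+\lambda x_3\big)^ne^{im\varphi}\,d\varphi .
\]
Differentiation shows that $Bq=-\lambda(1-\lambda^2)\partial_\lambda q-m\lambda q$. Since $Bp$ is divisible by $1-|x|^2$, the polynomial $Bq$ is divisible by $|x|^2$, and so it vanishes at $x=(i,0,1)$. At this point Laplace's integral formula identifies $q$ with a nonzero constant times $(1-\lambda^2)^{|m|/2}Q_{n,|m|}(\lambda)$. Therefore
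\[
(1-\lambda^2)Q'(\lambda)+(m-|m|\lambda)Q(\lambda)=0 .
\]
This excludes $d=0$. Division by $1\mp\lambda$ finishes the proof.
\end{proof}

\begin{lm}[Greenspan's Cancellation]\label{lm:green}
Let $\varphi\in V_\infty\cap\ker L$ be real, and let $Lw=i\lambda w$. Then $\Re b(w,\varphi,\bar w)=0$.
\end{lm}

\begin{proof}
The field $e_3\times\varphi$ is a gradient and $\dv\varphi=0$, so $\varphi$ does not depend on $x_3$. Tangency at the points $(x_h,\pm x_3)\in\Gamma$ gives $\varphi_3=\varphi_r=0$. Hence $\varphi=\chi\,e_3\times x$ with $\chi$ a polynomial in $r^2$, and
\[
\Re b(w,\varphi,\bar w)=\int_\Omega r\,\partial_r\chi\,\Re(w_\theta\bar w_r)\,dx .
\]
By continuity and orthogonality in $\theta$, we may assume that $w$ is a polynomial field of a single order $m$. If $\lambda=0$, then $w_r=0$. Otherwise write $i\lambda w-e_3\times w=\nabla p$. The $\theta$-component reads $i\lambda w_\theta=w_r+imp/r$, so the integral equals $\frac m\lambda\int_\Omega\nabla\chi\cdot\Re(p\bar w)\,dx$. This is zero, because $\Re(p\bar w)$ is tangent to $\Gamma$ and has divergence $\Re(\nabla p\cdot\bar w)=0$.
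\end{proof}

\subsection{Perturbed Formulation}

Choose the coordinates so that $\zeta=\omega e_3$ with $\omega>0$, and write
\begin{equation}\label{frame}
u(x,t)=\omega e_3\times x+\mathcal R_{\omega t}\,v(\mathcal R_{-\omega t}x,t).
\end{equation}
Then \eqref{NS}--\eqref{BC} is equivalent to
\begin{equation}\label{pert}
\ip{\dt v}\varphi+2\omega\ip{Lv}\varphi+\nu\fa(v,\varphi)+b(v,v,\varphi)=0\qquad(\varphi\in V),
\end{equation}
with $v(0)=v_0=u_0-\omega e_3\times x\in S^\perp$.

\begin{thm}[Main Theorem in the Rotating Frame]\label{thm:pert}
For all $\nu,R>0$ there is $\omega_0$ such that the following holds. If $\omega\ge\omega_0$, $v_0\in V\cap S^\perp$ and $\nm{v_0}_X\le R$, then \eqref{pert} has a solution $v\in C([0,\infty);V)\cap L^2(0,\infty;H^2)$. It satisfies $\nm{v(t)}_{H^1}\le Ce^{-\sigma t}$ with $\sigma=\sigma(\nu)>0$.
\end{thm}

A \emph{Galerkin solution} of level $J$ is the real function $v:[0,\infty)\to V_J$ which satisfies \eqref{pert} for $\varphi\in V_J$ and has the initial value $\Pi_Jv_0$. By \eqref{cons} and $LS\subset S$, it stays in $S^\perp$.

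\section{Energy Estimates}\label{sec:energy}

We shall test \eqref{pert} with $\Lambda v$. This removes the Coriolis term. The viscous term has a good sign, including at the boundary.

\begin{lm}\label{lm:diss}
There is $c_0>0$ such that $\fa(u,\Lambda u)\ge c_0\nm u_Y^2$ for all real $u\in V_\infty\cap S^\perp$.
\end{lm}

\begin{proof}
From $\partial_jE=(E+1)\partial_j$ we get $\partial_j\Lambda=(\Lambda+2E+4)\partial_j$. Also $\ip{2Ef}f=\nm f_{L^2(\Gamma)}^2-3\nm f^2$. Hence
\[
\fa(u,\Lambda u)=2\big(\nm{Du}_X^2+\nm{Du}^2+\nm{Du}_{L^2(\Gamma)}^2\big).
\]
By Lemma \ref{lm:korn}, it remains to bound $\nm{\nabla_*\nabla u}$ by $\nm{Du}_X$. The identity
\[
\partial_j\partial_ku_i=\partial_j(Du)_{ik}+\partial_k(Du)_{ij}-\partial_i(Du)_{jk}
\]
bounds $\nm{\varrho^{1/2}\nabla^2u}$. The field $w=Z_iu-e_i\times u$ is the derivative of $u$ under rotations about $e_i$, so it belongs to $V\cap S^\perp$. A second application of Lemma \ref{lm:korn} gives
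\[
\nm{Z_i\nabla u}\lesssim\nm{\nabla w}+\nm{\nabla u}\lesssim\nm{Dw}+\nm{\nabla u}\lesssim\nm{Z_iDu}+\nm{Du}.\qedhere
\]
\end{proof}

\begin{lm}\label{lm:bil}
For $u\in V_\infty$ and $w\in Y$,
\begin{align}
\nm{u\cdot\nabla w}&\lesssim\nm u_X\nm w_X^{1/6}\nm w_Y^{5/6},\label{bil1}\\
\nm{u\cdot\nabla w}&\lesssim\nm u_{C^1}\nm w_X.\label{bil2}
\end{align}
\end{lm}

\begin{proof}
We decompose $u\cdot\nabla w=u\cdot M\nabla w+(x\cdot u)Ew$. As $x\cdot u=0$ on $\Gamma$, we have $|x\cdot u|\lesssim\varrho\nm u_{C^1}$, and \eqref{bil2} follows.

Since $\nm{M\nabla w}\le\nm w_X$ and $\nm{M\nabla w}_{H^1}\lesssim\nm w_Y$, we have
\[
\nm{u\cdot M\nabla w}\le\nm u_{L^4}\nm{M\nabla w}_{L^4}\lesssim\nm u_X\nm w_X^{1/4}\nm w_Y^{3/4}.
\]
The condition $\dv u=0$ gives $E(x\cdot u)=x\cdot u-M:\nabla u$. Together with $\nabla=M\nabla+xE$, this shows $\nm{x\cdot u}_{H^1}\lesssim\nm u_X$. By Lemma \ref{lm:emb},
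\[
\nm{(x\cdot u)Ew}\le\nm{x\cdot u}_{L^6}\nm{\nabla w}^{1/3}\nm{\nabla w}_{L^4}^{2/3}\lesssim\nm u_X\nm w_X^{1/6}\nm w_Y^{5/6}.
\]
As $\nm w_X\le\nm w_Y$, these two bounds give \eqref{bil1}.
\end{proof}

From now on $\kappa=c_0\nu$.

\begin{prop}\label{prop:energy}
Every Galerkin solution with $\nm{v_0}_X\le R$ satisfies $\nm{v(t)}\le R$ and
\begin{gather}
\tfrac12\tfrac d{dt}\nm v_X^2+\kappa\nm v_Y^2\le-b(v,v,\Lambda v),\label{E1}\\
\tfrac d{dt}\nm v_X^2+\kappa\nm v_Y^2\le C_\nu\nm v_X^{14}.\label{E2}
\end{gather}
Moreover there are $\epsilon_0=\epsilon_0(\nu)$ and $T_*=T_*(\nu,R)$ such that, for some $t_0\le T_*$ and all $t\ge t_0$,
\begin{equation}\label{E3}
\nm{v(t)}_X\le\epsilon_0,\qquad\tfrac d{dt}\nm v_X^2+\tfrac\kappa2\nm v_Y^2\le0 .
\end{equation}
None of the constants depends on $\omega$ or $J$.
\end{prop}

\begin{proof}
We have $\Lambda v\in V_J$ and $\ip{Lv}{\Lambda v}=0$, so Lemma \ref{lm:diss} gives \eqref{E1}. By \eqref{bil1} and \eqref{chain}, $|b(v,v,\Lambda v)|\lesssim\nm v_X^{7/6}\nm v_Y^{11/6}$. Young's inequality yields \eqref{E2}.

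Choose $\epsilon_0$ with $C_\nu\epsilon_0^{12}=\kappa/2$. Then \eqref{E3} holds from any time at which $\nm v_X\le\epsilon_0$. Testing with $v$ and using Lemma \ref{lm:korn}, we find $\nm{v(t)}\le R$ and $\nu\int_0^\infty\nm v_X^2\,dt\lesssim R^2$. So such a time occurs before $T_*=CR^2/(\nu\epsilon_0^2)$.
\end{proof}

\section{Resonances}\label{sec:res}

The aim of this section is the following statement. It says that three waves of large and not too different degrees can resonate only if each has almost maximal order.

\begin{prop}\label{prop:res}
There are absolute constants $N_0,C_1$ with the following property. Let three basis elements have nonzero frequencies with $\lambda_1+\lambda_2+\lambda_3=0$. Suppose that their degrees satisfy $N:=\max n_i\ge N_0$ and $\min n_i\ge N^{1/12}$. Then $d_i\le C_1\log^2N$ for $i=1,2,3$.
\end{prop}

\subsection{The Frequency Polynomials}

Let $n\ge2$ and $0\le m<n$. Write $Q=Q_{n,m}$, $f=f_{n,m}$ and $d=n-m=2s+\delta$ with $\delta\in\{0,1\}$. The polynomial $Q$ is a Gegenbauer polynomial, and we recall that
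\begin{gather}
(1-x^2)Q''-2(m+1)xQ'+\eta Q=0,\qquad\eta=d(n+m+1),\label{ode}\\
Q(x)=x^\delta F(-s,\beta;\gamma;x^2),\qquad\gamma=\delta+\tfrac12,\quad\beta=m+s+\gamma .\label{hyp}
\end{gather}
Here
\[
F(-s,\beta;\gamma;z)=\sum_{j=0}^sc_jz^j,\qquad c_j=\frac{(-s)_j(\beta)_j}{j!\,(\gamma)_j}=(-1)^j\binom sj\frac{(\beta)_j}{(\gamma)_j},
\]
and $(a)_j=a(a+1)\cdots(a+j-1)$. By the Chu--Vandermonde formula, $Q(1)=\pm(m+1)_s/(\gamma)_s$. The leading coefficient of $f$ is $nc_s$.

We say that $\lambda$ is \emph{of type} $(n,m)$ if $f_{n,m}(\lambda)=0$ and $\lambda\notin\{0,-1\}$. Its Galois conjugates are then of the same type.

\begin{lm}\label{lm:arch}
If $\lambda$ is of type $(n,m)$, then $\lambda\in(-1,1)$ and
\[
|\lambda|\le4\sqrt{d/n},\qquad|Q(\lambda)|\ge\frac{1+\lambda}{3n}.
\]
\end{lm}

\begin{proof}
The zeros $z_1<\dots<z_d$ of $Q$ lie in $(-1,1)$. Rolle's theorem for $(1+x)^mQ$ shows that $\lambda\in(-1,z_d)$.

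For the first inequality we may assume $d\le n/2$. The $z_i$ are the eigenvalues of the Jacobi matrix with zero diagonal and off-diagonal entries $((k^2-m^2)/(4k^2-1))^{1/2}$, $m<k<n$. These entries are at most $(4d/3n)^{1/2}$, so $|z_i|\le2(4d/3n)^{1/2}$. If $\lambda<z_1$, then
\[
\frac m{1+\lambda}=\sum_i\frac1{z_i-\lambda}\le\frac d{z_1-\lambda}.
\]
Since $z_1\le0$, this gives $z_1-\lambda\le d/m\le2d/n$. The first inequality follows.

By \eqref{ode}, the function $\Phi=Q^2+(1-x^2)Q'^2/\eta$ has derivative $(4m+2)xQ'^2/\eta$. So $\Phi(\lambda)\ge\Phi(0)\ge1/\eta$. Insert $Q'(\lambda)=-mQ(\lambda)/(1+\lambda)$ and use $4\eta+m^2\le9n^2$.
\end{proof}

For a prime $p$ let $|\cdot|_p$ be the absolute value of $\overline{\QQ}_p$ with $|p|_p=1/p$. We claim that
\begin{equation}\label{coef}
\begin{aligned}
&|c_j|_p\le2n,&&|c_s|_p\ge1/(2n),&&|Q(1)|_p\ge1/n&&(p\text{ odd}),\\
&|c_j|_2\le1,&&|c_s|_2=1,&&|Q(1)|_2\ge2^{-d}/n .
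\end{aligned}
\end{equation}
Indeed, take two progressions of equal length, each consisting of consecutive integers or of consecutive odd integers. The numbers of their terms divisible by an odd prime power differ by at most one. This gives the first line. For the second, $(\beta)_j/(\gamma)_j$ is a quotient of odd integers. Also the $2$-adic valuation of $Q(1)$ is $s$ plus that of $s!\binom{m+s}s$, hence at most $2s+\log_2n$.

Gauss's lemma and \eqref{coef} give, for every $p$,
\begin{equation}\label{mahler}
\prod_{z\in\overline{\QQ}_p:\ f(z)=0}\max(1,|z|_p)\le4n^3 .
\end{equation}

Call an algebraic number \emph{exceptional} if one of its conjugates $z\in\overline{\QQ}_2$ satisfies $|z-1|_2\ge1$. This property is invariant under a change of sign. For all positive $\beta',\gamma'\in\frac12+\mathbb Z$ and all integers $s'\ge0$,
\begin{equation}\label{mod2}
F(-s',\beta';\gamma';z)\equiv(1+z)^{s'}\pmod 2 .
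\end{equation}
The leading coefficient on the left is a $2$-adic unit. Hence $F(-s',\beta';\gamma';\lambda^2)\ne0$ if $\lambda$ is exceptional.

\begin{lm}\label{lm:two}
At most one root $z\in\overline{\QQ}_2$ of $f$ satisfies $|z-1|_2\ge1$.
\end{lm}

\begin{proof}
It suffices to find a multiple of $f$ whose reduction modulo $2$ is nonzero and divisible by $(1+x)^{d-1}$. If $d$ is odd, \eqref{hyp} and \eqref{mod2} give $Q\equiv x(1+x)^{d-1}$ and $Q'\equiv(1+x)^{d-1}$. Thus
\[
f\equiv(1+x)^{d-1}(1+x+mx).
\]
If $d$ is even, then $Q'=-d\,(\beta/\gamma)\,xF(1-s,\beta+1;\gamma+1;x^2)$. Write $(m,d)=2^t(m',d')$ with $m',d'$ integers which are not both even. Then
\[
2^{-t}f\equiv(1+x)^{d-1}\big(m'+(m'+d')x\big).\qedhere
\]
\end{proof}

\subsection{Height Estimates}

Let $\lambda$ be of type $(n,m)$. Let $D$ be its degree over $\QQ$, and let $g\in\mathbb Z[x]$ be its primitive minimal polynomial, with leading coefficient $a>0$. We write $\EE_p$ and $\EE_\infty$ for the averages over the $D$ conjugates of $\lambda$ in $\overline{\QQ}_p$ and in $\mathbb C$. The height of $\lambda$ is
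\[
h(\lambda)=\sum_p\EE_p\log\max(1,|\lambda|_p)=\frac{\log a}D .
\]
Since $|g(0)|\ge1$,
\begin{equation}\label{small}
h(\lambda)\ge\log(1/\rho)\quad\text{if all complex conjugates have modulus at most }\rho .
\end{equation}
By Lemma \ref{lm:arch}, $Q(\lambda)\ne0$ and $\EE_\infty\log|Q(\lambda)|\ge-\log(3n)-h(\lambda)$, where we used $|g(-1)|\ge1$. The product formula therefore gives
\begin{equation}\label{product}
\sum_p\EE_p\log|Q(\lambda)|_p\le\log(3n)+h(\lambda).
\end{equation}
We now bound the left side from below. Call $p$ \emph{good} if it does not divide $2a\,g(1)g(-1)$, and \emph{bad} otherwise. Put $\ell_d=\operatorname{lcm}(1,\dots,d)$.

\begin{lm}\label{lm:local}
For every conjugate $\lambda\in\overline{\QQ}_p$,
\[
\frac{|Q(\lambda)|_p}{|\ell_d|_p}\ge
\begin{cases}
1,&p\text{ good},\\
(2n)^{-1}\max(1,|\lambda|_p)^d,&p\text{ odd},\\
n^{-1}\max\big(|1-\lambda^2|_2^{1/2},\ \frac12\max(1,|\lambda|_2)\big)^d,&p=2 .
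\end{cases}
\]
\end{lm}

\begin{proof}
Write $|\cdot|=|\cdot|_p$ and $\rho=\min(|\lambda-1|,|\lambda+1|)$. The Gauss norm
\[
[P]=\max_k\,|P^{(k)}(\lambda)/k!|\,\rho^k
\]
is multiplicative on polynomials and extends to rational functions. We have $[1-x^2]=|1-\lambda^2|$. Hence $|P(\lambda)|\le[P]$ for $P$ in the ring $\QQ[x,(1-x^2)^{-1}]$.

Call a power series in $t$, with rational functions of $x$ as coefficients, \emph{tame} if its $k$-th coefficient has norm at most $\rho^{-k}$. For a nonzero polynomial $P$, the series $P(x+t)/P(x)$ and its inverse are tame. Products of tame series are tame.

Repeated differentiation of \eqref{ode} gives $y^{(k)}/k!=A_ky+B_ky'$ for every solution $y$, with $A_k,B_k\in\QQ[x,(1-x^2)^{-1}]$. The Wronskian is $(1-x^2)^{-m-1}$, so reduction of order yields
\begin{align*}
\sum_kB_kt^k&=\frac{Q(x+t)}{Q(x)}\int_0^t\Big(\frac{1-x^2}{1-(x+t')^2}\Big)^{m+1}\Big(\frac{Q(x)}{Q(x+t')}\Big)^2dt',\\
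\sum_kA_kt^k&=\frac{Q(x+t)}{Q(x)}-\frac{Q'(x)}{Q(x)}\sum_kB_kt^k .
\end{align*}
Up to order $d$, the integration divides the coefficients by integers not exceeding $d$. So $[B_k]\le\rho^{1-k}/|\ell_d|$ and $[A_k]\le\rho^{-k}/|\ell_d|$ for $k\le d$. We apply this to $y=Q$ at $x=\lambda$. Since $f(\lambda)=0$ implies $\rho|Q'(\lambda)|\le|Q(\lambda)|$, we obtain
\[
|Q(\lambda)|\ge|\ell_d|\,[Q].
\]

The norm $[Q]$ is the supremum of $|Q|$ on the disc $|z-\lambda|\le\rho$, which contains $1$ or $-1$. Thus $[Q]\ge|Q(1)|$, and also $[Q]\ge|c_s|\rho^d$. If $p$ is good, this is the unit disc and $[Q]=\max_j|c_j|\ge1$. If $p$ is odd, use \eqref{coef} and note that $\rho=|\lambda|$ when $|\lambda|>1$. If $p=2$, then \eqref{coef} gives $[Q]\ge n^{-1}\max(\rho,\frac12)^d$. Both entries of the maximum in the statement are at most $\max(\rho,\frac12)$.
\end{proof}

\begin{lm}\label{lm:height}
There is an absolute constant $C_0$ such that $h(\lambda)>C_0$ implies $d\le C_0D\log n$.
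\end{lm}

\begin{proof}
Put $h=h(\lambda)$. As $|g(1)g(-1)|<a^2$, there are at most $1+3Dh/\log2$ bad primes. Inserting Lemma \ref{lm:local} into \eqref{product}, we get
\[
dh-d\log2-\log\ell_d-\Big(1+\frac{3Dh}{\log2}\Big)\log(2n)\le\log(3n)+h .
\]
By Chebyshev's bound $\log\ell_d\lesssim d$, so $dh\lesssim d+(1+Dh)\log n$. If $d/(D\log n)$ exceeds a suitable constant, this gives $h\lesssim1$.
\end{proof}

\begin{lm}\label{lm:finite}
A fixed exceptional number $\lambda$ is of type $(n,m)$ for only finitely many pairs $(n,m)$.
\end{lm}

\begin{proof}
Suppose there are such pairs with $n\to\infty$. Lemma \ref{lm:arch} gives $d\ge\lambda^2n/16$. Fix $\varepsilon>0$. We claim that, for large $n$,
\begin{equation}\label{claim}
|Q(\lambda)|_p\ge1\qquad\text{for all primes }p>\varepsilon n\text{ and all conjugates of }\lambda .
\end{equation}

For large $n$ these primes are good and $|\lambda|_p=1$. Suppose \eqref{claim} fails. Divide $Q$ by a coefficient of maximal absolute value, which is at least $1$, and reduce modulo the maximal ideal. The reduction vanishes at $\lambda$. So does its derivative, because $f(\lambda)=0$. By \eqref{ode}, the Taylor coefficients at $\lambda$ of orders $2,\dots,p-1$ vanish in turn. Hence the normalized reduction of $\sum c_jz^j$ is divisible by $(z-\lambda^2)^p=z^p-\lambda^{2p}$. Sort the exponents by their residue $j_0\in[0,p)$ modulo $p$. We find that, for each $j_0$,
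\begin{equation}\label{class}
\Big|\sum_ic_{j_0+pi}\lambda^{2pi}\Big|_p<\max_j|c_j|_p .
\end{equation}
We choose a class $j_0$ which contains a coefficient of maximal absolute value.

For $y\in\frac12\mathbb Z$, exactly one factor of $(y)_p$ has the form $py^*$ with $y^*\in y+\mathbb Z$. The product of the other factors is $-1$ modulo $p$, and $(y+p)^*=y^*+1$. Put
\[
s'=\lfloor(s-j_0)/p\rfloor,\qquad\beta'=(\beta+j_0)^*,\qquad\gamma'=(\gamma+j_0)^* .
\]
For $j=j_0+pi$ with $0\le i<s'$ we obtain
\[
\frac{c_{j+p}}{c_j}=\frac{(j-s)_p(\beta+j)_p}{(1+j)_p(\gamma+j)_p}\equiv\frac{(i-s')(\beta'+i)}{(1+i)(\gamma'+i)}\pmod p .
\]
The four factors on the right are nonzero elements of $\frac12\mathbb Z$ of modulus at most $n/p<1/\varepsilon$. So they are $p$-adic units for large $n$. Therefore \eqref{class} says that $F(-s',\beta';\gamma';\lambda^{2p})$ reduces to zero. By the Frobenius map, so does $F(-s',\beta';\gamma';\lambda^2)$. This last number belongs to a finite set depending only on $\varepsilon$ and $\lambda$, and it is nonzero by \eqref{mod2}. Hence it is a $p$-adic unit for large $p$. This contradiction proves \eqref{claim}.

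At the finitely many bad primes, Lemma \ref{lm:local} gives
\[
|Q(\lambda)|_p\ge|\ell_d|_p\,|1-\lambda^2|_p^{d/2}/(2n).
\]
At good primes $|1-\lambda^2|_p=1$. The product formula shows that
\[
c:=\sum_p\EE_p\log|1-\lambda^2|_p=-\EE_\infty\log(1-\lambda^2)>0 .
\]
There are $O(\varepsilon n/\log n)$ primes $p\le\varepsilon n$, and each satisfies $|\ell_d|_p\ge1/n$. So \eqref{product}, \eqref{claim} and Lemma \ref{lm:local} imply
\[
\tfrac12cd\le C\varepsilon n+C_\lambda\log n
\]
for large $n$, with $C$ absolute. For small $\varepsilon$ this contradicts $d\ge\lambda^2n/16$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:res}}

By Lemma \ref{lm:disp}, $\pm\lambda_i$ is of type $(n_i,|m_i|)$. Let $D_i$ be its degree over $\QQ$. Consider all embeddings of the field $\QQ(\lambda_1,\lambda_2,\lambda_3)$ into $\overline{\QQ}_2$. In none of them can the three numbers all be congruent to $1$, since their sum is zero. So one of them, say $\lambda_1$, is not congruent to $1$ in at least a third of the embeddings. By Lemma \ref{lm:two}, this proportion is at most $1/D_1$. Thus $\lambda_1$ is exceptional and $D_1\le3$.

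Only finitely many numbers of degree at most $3$ have height at most $C_0$ and all conjugates in $(-1,1)$. Since $n_1\ge N^{1/12}$, Lemma \ref{lm:finite} shows that $h(\lambda_1)>C_0$ when $N$ is large. Lemma \ref{lm:height} now gives $d_1\lesssim\log N$. By Lemma \ref{lm:arch} and \eqref{small}, we even have $h(\lambda_1)>2C_0$ for large $N$.

Next we bound $D_2$ and $D_3$. As $h(\lambda_1)>0$ and $D_1\le3$, there is a prime $p$ such that $|\lambda_1|_p\ge p^{1/3}$ in at least a third of the embeddings into $\overline{\QQ}_p$. In each of these, $|\lambda_2|_p$ or $|\lambda_3|_p$ is at least $p^{1/3}$. So for $i=2$ or $i=3$, at least $D_i/6$ conjugates of $\lambda_i$ have this size. Then \eqref{mahler} gives $D_i\lesssim\log N$. The other degree is at most $3D_i$. Hence $D_2,D_3\lesssim\log N$.

The ultrametric inequality gives $h(\lambda_1)\le h(\lambda_2)+h(\lambda_3)$, so we may assume $h(\lambda_2)>C_0$. Lemma \ref{lm:height} yields $d_2\lesssim\log^2N$. By Lemma \ref{lm:arch}, all conjugates of $\lambda_3=-\lambda_1-\lambda_2$ are then $O(N^{-1/24}\log N)$. So \eqref{small} gives $h(\lambda_3)>C_0$ for large $N$, and Lemma \ref{lm:height} yields $d_3\lesssim\log^2N$. \qed

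\section{Synthesis and Asymptotic Stability}\label{sec:syn}
\subsection{Estimates on the Resonant Nonlinearity}

Call $(k_1,k_2,k_3)$ a \emph{wave triad} if $b(\phi_{k_1},\phi_{k_2},\phi_{k_3})\neq0$ and the three frequencies are nonzero with sum zero. The next two lemmas deal with the modes singled out by Proposition \ref{prop:res}.

\begin{lm}\label{lm:count}
Let $\Delta\ge1$. Each mode belongs to $O(\Delta^5)$ wave triads in which all three $d_{k_i}$ are at most $\Delta$.
\end{lm}

\begin{proof}
By \eqref{hyp}, $f_{m+d,m}(x)$ is for fixed $d$ a polynomial $f_d(x;m)$ of degree $d$ in $x$ and of degree at most $d/2+1$ in $m$. As $|m|\to\infty$ in $\mathbb C$, the polynomial $m^{\delta/2-1}f_d(y/\sqrt m;m)$ converges to
\[
y^\delta\sum_{j=0}^s\frac{(-s)_j}{j!\,(\gamma)_j}y^{2j},
\]
which has degree $d$. So all roots of $f_d(\cdot\,;m)$ tend to zero.

Let the given mode have order $m_3$ and frequency $\lambda_3\neq0$. Fix $d_1,d_2\le\Delta$ and the signs $\sigma_1,\sigma_2$ of the other two orders, and put $t=|m_1|$. By \eqref{select} and Lemma \ref{lm:disp}, $x=\lambda_1$ is a common root of
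\[
f_{d_1}(\sigma_1x;t)\qquad\text{and}\qquad f_{d_2}\big(-\sigma_2(\lambda_3+x);-\sigma_2(m_3+\sigma_1t)\big).
\]
Their resultant is a polynomial in $t$ of degree at most $3\Delta^2$. It is not identically zero, because as $t\to\infty$ the roots of the first polynomial tend to $0$ and those of the second to $-\lambda_3$. So there are at most $3\Delta^2$ choices for $t$, and then at most $\Delta$ for $\lambda_1$. By Lemma \ref{lm:disp}, these data determine the other two modes.
\end{proof}

\begin{lm}\label{lm:equator}
Let $\phi$ be a basis element of degree $n$ with $d\le\Delta$, where $1\le\Delta\le n/10$. Then
\[
\nm{\nabla\phi}\lesssim n\Delta,\qquad\nm{\phi/|x|}\lesssim\Delta,\qquad\nm{\,|x|\phi}_{L^\infty}\lesssim(n\Delta)^{3/4}.
\]
\end{lm}

\begin{proof}
Let $\psi$ be a polynomial of degree at most $n$ with $\partial_\theta\psi=i\mu\psi$ and $|\mu|\ge n-3\Delta$. Since $Z_3=\partial_\theta$,
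\[
\nm{\varrho^{1/2}\nabla\psi}^2\le\nm{\nabla_*\psi}^2-\mu^2\nm\psi^2\le\big(n(n+3)-\mu^2\big)\nm\psi^2\lesssim n\Delta\nm\psi^2 .
\]
Now let $\psi$ be one of $\phi_1\pm i\phi_2$, $\phi_3$. The bound above applies to $\psi$, and also to $(\partial_1\pm i\partial_2)\psi$ and $\partial_3\psi$. The first inequality in \eqref{hardy}, used for $\nabla\psi$, gives $\nm{\nabla\psi}^2\lesssim n\Delta\nm\psi\nm{\nabla\psi}$. Also $|\mu\psi|\le|x||\nabla\psi|$. This proves the first two estimates.

For $0<\rho\le1$, the function $y=\psi(\rho\,\cdot)$ is a spherical polynomial of degree at most $n$ on $\mathbb S^2$. With $\vartheta$ the colatitude and norms in $L^2(\mathbb S^2)$,
\[
\nm{\partial_\vartheta y}^2+\mu^2\nm{y/\sin\vartheta}^2\le n(n+1)\nm y^2 .
\]
Hence $\nm{\partial_\vartheta y}^2\lesssim n\Delta\nm y^2$ and $\nm{y/\sin\vartheta}\lesssim\nm y$. As $|y|$ depends only on $\vartheta$ and vanishes at the poles,
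\[
\sup|y|^2\le2\int_0^\pi|y||\partial_\vartheta y|\,d\vartheta\lesssim(n\Delta)^{1/2}\nm y^2 .
\]
Finally, integration in the radius gives
\[
\rho^2\nm y^2\le2\int_\Omega\big(|\psi|^2/|x|+|\psi||\nabla\psi|\big)dx\lesssim n\Delta .\qedhere
\]
\end{proof}

\begin{lm}\label{lm:wave}
For every $U=\sum\alpha_k\phi_k\in H$,
\[
\sum_{\text{\rm wave triads}}n_{k_3}^2\,|b(\phi_{k_1},\phi_{k_2},\phi_{k_3})|\,|\alpha_{k_1}\alpha_{k_2}\alpha_{k_3}|\lesssim\nm U\sum_kn_k^{31/8}|\alpha_k|^2 .
\]
\end{lm}

\begin{proof}
Let $N$ be a power of $2$, and consider the triads whose largest degree lies in $[N,2N)$. By \eqref{select}, their two largest degrees lie in $[N/2,2N)$. Put $A_N=\sum_{N/2\le n_k<2N}|\alpha_k|^2$. It suffices to bound their contribution by a constant times $N^{31/8}\nm UA_N$. This is trivial for bounded $N$, so let $N$ be large.

Suppose first that the smallest degree $K$ is at most $(2N)^{1/12}$. For polynomials of degree at most $K$, \eqref{chain} gives $\nm{\nabla\psi}\lesssim K^2\nm\psi$. Since $H^3\subset C^1$, the mode of degree $K$ has $C^1$ norm $O(K^6)$. Thus $|b|\lesssim K^6N$. This follows from \eqref{bil2} if the mode is in the first slot, directly if it is in the second, and by antisymmetry if it is in the third.

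Given this mode and a second one, the order and the frequency of the third are fixed, and its degree has at most $2K+1$ possible values. By Lemma \ref{lm:disp} and Schur's test, these triads contribute at most a constant times
\[
N^3A_N\sum_{n_k\le(2N)^{1/12}}n_k^7|\alpha_k|\lesssim N^{3+17/24}\nm UA_N .
\]

For the remaining triads, Proposition \ref{prop:res} gives $d_{k_i}\le\Delta:=C_1\log^2(2N)$. By Lemma \ref{lm:equator},
\[
|b(\phi_{k_1},\phi_{k_2},\phi_{k_3})|\le\nm{\,|x|\phi_{k_1}}_{L^\infty}\nm{\nabla\phi_{k_2}}\nm{\phi_{k_3}/|x|}\lesssim N^{7/4}\Delta^3 .
\]
Bound the coefficient of smallest degree by $\nm U$, and use Lemma \ref{lm:count} for the other two. The contribution is $O(N^{15/4}\Delta^8\nm UA_N)$, which is admissible.
\end{proof}

For real $U\in H$, let $U_\lambda$ be the orthogonal projection of $U$ onto $\ker(L-i\lambda)$. Then $U_{-\lambda}=\overline{U_\lambda}$ and $\sum_\lambda\nm{U_\lambda}_X^2=\nm U_X^2$. From now on $g$ denotes the geostrophic part $U_0$. Define
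\[
\mathfrak D(U)=\sum_\lambda\nm{U_\lambda}_Y^2,\qquad
\mathfrak T_K(U)=\sum_{\lambda_1+\lambda_2+\lambda_3=0}b\big(\Pi_KU_{\lambda_1},U_{\lambda_2},\Lambda U_{\lambda_3}\big).
\]

\begin{lm}\label{lm:T}
If $\nm U\le R$ and $\mathfrak D(U)<\infty$, then for all $K$
\[
|\mathfrak T_K(U)|\le\kappa\,\mathfrak D(U)+C_{\nu,R}\big(1+\nm g_X^{12}+\nm g_Y^2\big)\nm U_X^2 .
\]
\end{lm}

\begin{proof}
By \eqref{chain}, $\sum n_k^4|\alpha_k|^2\lesssim\mathfrak D(U)$. So Lemma \ref{lm:wave} and Young's inequality bound the terms with three nonzero frequencies by $\frac\kappa2\mathfrak D(U)+C_{\nu,R}\nm U^2$.

By \eqref{bil1}, the terms with $\lambda_1=0$ are bounded by a constant times $\nm g_X\sum_\lambda\nm{U_\lambda}_X^{1/6}\nm{U_\lambda}_Y^{11/6}$. Those with $\lambda_2=0$ or $\lambda_3=0$ are bounded by a constant times $\nm g_Y\sum_\lambda\nm{U_\lambda}_X\nm{U_\lambda}_Y$. Apply Young's inequality to each summand.
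\end{proof}

\subsection{Averaging}

\begin{prop}\label{prop:avg}
There is $M_0=M_0(\nu,R)$ with the following property. Let $v^j$ be Galerkin solutions with angular velocities $\omega_j\to\infty$, levels $J_j\to\infty$ and $\nm{v^j(0)}_X\le R$. Assume that they are bounded in $L^\infty(0,T;X)\cap L^2(0,T;Y)$ for some $T\le T_*+1$. Then, along a subsequence,
\[
\limsup_j\nm{v^j(t)}_X^2\le M_0\qquad\text{for all }t\in[0,T].
\]
\end{prop}

The constant $M_0$ does not depend on the assumed bound.

\begin{proof}
\emph{Step 1: the limit profile.} Put $U^j=e^{2\omega_jtL}v^j$. By \eqref{pert}, each coefficient $\ip{U^j}{\phi_k}$ is bounded in $H^1(0,T)$. Together with the bound in $X$, this shows that along a subsequence $U^j\to U$ in $C([0,T];H)$. We have $U\in L^\infty(0,T;X)$, $\nm{U(t)}\le R$ and $U(t)\in S^\perp$.

By the Riemann--Lebesgue lemma, $e^{2i\omega_j\lambda t}v^j\rightharpoonup U_\lambda$ in $L^2(0,T;H)$, and hence in $L^2(0,T;Y)$. For a finite set $\mathcal F$ of frequencies, expand the inequality
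\[
\int_0^t\Big\|v^j-\sum_{\lambda\in\mathcal F}e^{-2i\omega_j\lambda t'}U_\lambda\Big\|_Y^2dt'\ge0 .
\]
Letting $j\to\infty$ and then enlarging $\mathcal F$, we obtain
\begin{equation}\label{bessel}
\int_0^t\mathfrak D(U)\,dt'\le\liminf_j\int_0^t\nm{v^j}_Y^2\,dt' .
\end{equation}

\emph{Step 2: the geostrophic part.} Let $G_K$ be the space of real fields in $V_K\cap S^\perp\cap\ker L$, and test \eqref{pert} with $\varphi\in G_K$. The Coriolis term vanishes. The form $w\mapsto b(w,\varphi,w)$ is continuous on $H$, so
\[
\int_0^tb(v^j,v^j,\varphi)\,dt'\longrightarrow-\int_0^t\sum_\lambda\Re b(U_\lambda,\varphi,\overline{U_\lambda})\,dt'=0
\]
by Lemma \ref{lm:green}. Therefore $g=U_0$ satisfies
\begin{equation}\label{geo}
\tfrac d{dt}\ip g\varphi+\nu\fa(g,\varphi)=0\qquad(\varphi\in G_K).
\end{equation}

Let $g_K:[0,T]\to G_K$ solve \eqref{geo} with $g_K(0)=\Pi_Kg(0)$. Testing with $\Lambda g_K\in G_K$ gives
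\[
\nm{g_K(t)}_X^2+2\kappa\int_0^t\nm{g_K}_Y^2\,dt'\le R^2 .
\]
The energy estimate for $\Pi_Kg-g_K$ gives
\[
\nm{\Pi_Kg(t)-g_K(t)}^2\lesssim\nu\int_0^T\nm{g-\Pi_Kg}_{H^1}^2\,dt'\lesssim\nu\int_0^T\nm{(1-\Pi_K)\Lambda g}^2dt' .
\]
The right side tends to zero as $K\to\infty$, because $g\in L^2(0,T;Y)$. Hence
\begin{equation}\label{gbound}
\nm{g(t)}_X\le R,\qquad2\kappa\int_0^T\nm g_Y^2\,dt'\le R^2 .
\end{equation}

\emph{Step 3: the nonlinear term.} In this step the constants may depend on the assumed bound. By \eqref{chain}, $(1-\Pi_K)v^j$ is $O(K^{-1})$ in $L^2(0,T;X)$, and so it is $O(K^{-1/6})$ in $L^{12}(0,T;X)$. By \eqref{bil1} and \eqref{bil2}, for $K'\ge K$,
\[
\int_0^T\big|b(v^j,v^j,\Lambda v^j)-b(\Pi_Kv^j,\Pi_{K'}v^j,\Lambda v^j)\big|\,dt'\le CK^{-1/6}+C_K/K' .
\]
The field $\Pi_Kv^j\cdot\nabla\Pi_{K'}v^j$ is a polynomial of bounded degree. So the truncated term involves only finitely many coefficients of $U^j$. By the Riemann--Lebesgue lemma, its integral over $(0,t)$ converges to
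\[
\int_0^t\sum_{\lambda_1+\lambda_2+\lambda_3=0}b\big(\Pi_KU_{\lambda_1},\Pi_{K'}U_{\lambda_2},\Lambda U_{\lambda_3}\big)\,dt' .
\]
Only finitely many $\lambda_1$ occur here. By \eqref{bil2} and the Cauchy--Schwarz inequality in $\lambda_2$, the expression tends to $\int_0^t\mathfrak T_K(U)\,dt'$ as $K'\to\infty$. Letting $K\to\infty$, we conclude that
\begin{equation}\label{nonlin}
\limsup_j\Big|\int_0^tb(v^j,v^j,\Lambda v^j)\,dt'\Big|\le\sup_K\int_0^t|\mathfrak T_K(U)|\,dt' .
\end{equation}

\emph{Step 4: conclusion.} Put $y(t)=\limsup_j\nm{v^j(t)}_X^2$, so that $\nm{U(t)}_X^2\le y(t)$. Integrate \eqref{E1}, and use \eqref{bessel}, \eqref{nonlin} and Lemma \ref{lm:T}. The finite quantity $\kappa\int_0^t\mathfrak D(U)\,dt'$ appears on both sides and cancels. We are left with
\[
y(t)\le R^2+2C_{\nu,R}\int_0^t\big(1+\nm g_X^{12}+\nm g_Y^2\big)\nm U_X^2\,dt' .
\]
By \eqref{gbound}, the integral of the bracket over $(0,T)$ is bounded in terms of $\nu$ and $R$. Gr\"onwall's lemma bounds $\nm{U(t)}_X^2$, and then $y(t)$, in the same terms.
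\end{proof}

\subsection{Global A Priori Estimate and Asymptotic Stability}

\begin{prop}\label{prop:global}
Let $M_1=M_0+R^2+\epsilon_0^2+1$. There are $\omega_0$ and $J_0$, depending only on $\nu$ and $R$, such that every Galerkin solution with $\omega\ge\omega_0$, $J\ge J_0$ and $\nm{v_0}_X\le R$ satisfies $\nm{v(t)}_X^2<M_1$ for all $t\ge0$.
\end{prop}

\begin{proof}
Otherwise there are Galerkin solutions $v^j$ with $\omega_j,J_j\to\infty$, and first times $T_j$ at which $\nm{v^j(T_j)}_X^2=M_1$. By \eqref{E3} we have $T_j\le T_*$, so we may assume $T_j\to T_\infty$. By \eqref{E2} there is $\tau\in(0,1)$, independent of $j$, such that $\nm{v^j}_X^2\le2M_1$ on $[0,T_j+\tau]$. Again by \eqref{E2}, the hypotheses of Proposition \ref{prop:avg} hold with $T=T_\infty+\tau/2$ for large $j$.

Let $\varepsilon>0$ and $t=\max(0,T_\infty-\varepsilon)$. Integrating \eqref{E2} from $t$ to $T_j$ and passing to the limit, we get
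\[
M_1\le M_0+C_\nu M_1^7\varepsilon .
\]
This is false for small $\varepsilon$.
\end{proof}

\paragraph{Proof of the Main Theorems}
Let $\omega\ge\omega_0$. By Proposition \ref{prop:global}, \eqref{E2} and \eqref{E3}, the Galerkin solutions of level $J\ge J_0$ satisfy
\begin{equation}\label{final}
\sup_{t\ge0}\nm{v(t)}_X^2+\int_0^\infty e^{\kappa t/4}\nm v_Y^2\,dt\le C_{\nu,R}.
\end{equation}
As in Step 1 above, a subsequence converges in $C_{\rm loc}([0,\infty);H)$ and weakly in $L^2(0,\infty;Y)$ as $J\to\infty$. The limit $v$ takes values in $S^\perp$ and satisfies \eqref{final}. It solves \eqref{pert} in the weak sense, because $V_\infty$ is dense in $V$.

By \eqref{bil1} and \eqref{final}, the field $W=-\PP(v\cdot\nabla v)-2\omega Lv$ satisfies $\int_0^\infty e^{\kappa t/4}\nm W^2dt<\infty$. Let $A$ be the self-adjoint operator on $H$ defined by the form $\fa$ on $V$. By the regularity theorem of Solonnikov and \v S\v cadilov \cite{SS}, its domain consists of the fields in $V\cap H^2$ which satisfy \eqref{BC}, and $\nm w_{H^2}\lesssim\nm{Aw}+\nm w$ on it.

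Now $v$ is the unique weak solution of the linear problem $\dt v+\nu Av=W$ with $v(0)=v_0\in V$. The spectral theorem gives $v\in C([0,\infty);V)$ and
\[
\tfrac d{dt}\fa(v,v)+\nu\nm{Av}^2\le\nu^{-1}\nm W^2 .
\]
So $v\in L^2(0,\infty;H^2)$. Multiply the last inequality by $e^{\kappa t/4}$, integrate, and use \eqref{final} and Lemma \ref{lm:korn}. This yields $\nm{v(t)}_{H^1}\le Ce^{-\kappa t/8}$, and Theorem \ref{thm:pert} is proved.

Since $\nm{v_0}_X\le\nm{v_0}_{H^1}$, formula \eqref{frame} gives the solution of Theorem \ref{thm:main} and its decay. This solution belongs to $L^\infty(0,\infty;L^6)$. By Serrin's weak--strong uniqueness argument \cite{Ser}, which applies unchanged with the space $V$ and the form $\fa$, it coincides with every Leray--Hopf solution having the same initial value. \qed

\end{document}
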